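\documentclass[a4paper, reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\numberwithin{equation}{section}

\newcommand{\Orb}{\operatorname{Orb}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mcN}{\mathcal{N}}
\newcommand{\mcS}{\mathcal{S}}
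\newcommand{\mcV}{\mathcal{V}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\mfu}{\mathfrak{u}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

\title[A Regularity Theorem for Relative Characters]{A Regularity Theorem for Gan--Gross--Prasad Relative Characters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
By Harish-Chandra's regularity theorem, the irreducible characters of a reductive group over a local field of characteristic $0$ are locally integrable functions. In \cite{IZ}, A. Ichino and W. Zhang prove an analogue for tempered relative characters. It applies to the Gan--Gross--Prasad (GGP) pairs of corank one, such as $U(n)\subset U(n+1)\times U(n)$, and rests on the absolute convergence of the local period. In higher corank the period has to be regularized, and to our knowledge the local integrability of the relative characters has remained open. For Bessel models they are known to be smooth on a Zariski open subset, see \cite{AGM}. This neither controls their growth near the complement nor excludes a component supported there.

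In this paper we prove the regularity theorem for all GGP models, of Bessel or Fourier--Jacobi type and of any corank. We first state the results. Details on the definitions are given in Sections 2 and 3.

We fix a local field $F$ of characteristic $0$, archimedean or not, and a non-trivial unitary character $\psi$ of $F$. Let $W\subset V$ be a pair of spaces as in \cite{GGP}, over $F$ or over a quadratic extension. In the \emph{Bessel case} they are orthogonal or hermitian and $W^\perp$ is split of odd dimension. In the \emph{Fourier--Jacobi case} they are symplectic or skew-hermitian and $W^\perp$ is split of even dimension. The corank is $\dim W^\perp$. We write $G(V)$ for the $F$-points of the identity component of the isometry group and put $G:=G(V)\times G(W)$. In the symplectic case, one of the two factors is replaced by its metaplectic cover.

The GGP subgroup has the form $H=H_0\ltimes U$. Here $H_0$ is the diagonal copy of $G(W)$, or its cover, and $U$ is the unipotent radical of a parabolic subgroup. The group $H$ carries a homomorphism $\lambda:H\to F$ and a unitary representation $\rho$, which is trivial in the Bessel case and a Weil representation in the Fourier--Jacobi case. For smooth vectors $\phi,\phi'$ of $\rho$ we set
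$$\chi(h):=\pair{\rho(h)\phi}{\phi'}\,\psi(\lambda(h)).$$
The relative character of an irreducible tempered representation $\pi$ of $G$ is the distribution
$$J_\pi(f):=\int_H^*\tr\big(\pi(h)\pi(f)\big)\chi(h)\,dh,\qquad f\in C_c^\infty(G).$$
The star means that one cuts off the integral smoothly at $|\lambda(h)|\approx X$ and lets $X\to\infty$.

In the Bessel case we take $\chi=\psi\circ\lambda$. There is then an open subset $G_\reg\subset G$ of full measure on which $H\times H$ acts properly, with orbits that are closed in $G$. For $g\in G_\reg$ we have the orbital integral
$$\Orb_g(f):=\int_{H\times H}f(h_1gh_2)\chi(h_1h_2)^{-1}\,dh_1dh_2.$$
Let $\mu$ be the Plancherel measure of $G$. We prove the following two statements.

\begin{thm}[Regularity theorem]\label{thmA}
There is a real number $p>1$, depending only on the GGP model, with the following property. For every irreducible tempered representation $\pi$ of $G$ and all $\phi,\phi'$, there is a function $j_\pi\in L^p_\loc(G)$ such that
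$$J_\pi(f)=\int_Gf(g)j_\pi(g)\,dg\qquad\text{for all }f\in C_c^\infty(G).$$
\end{thm}

\begin{thm}[Fourier inversion]\label{thmB}
Assume that we are in the Bessel case and let $f\in C_c^\infty(G)$. Then
\begin{align}
J_\pi(f)&=\int_{H\backslash G_\reg/H}\Orb_g(f)\,j_\pi(g)\,dg &&\text{for every tempered }\pi,\label{weyl}\\
\Orb_g(f)&=\int J_\pi(f)\,\overline{j_\pi(g)}\,d\mu(\pi) &&\text{for almost every }g.\label{inversion}
\end{align}
The first integral converges absolutely, and the second converges absolutely in $L^p_\loc(G)$.
\end{thm}

In particular, a non-zero $J_\pi$ has non-zero restriction to every open subset of full measure. So every tempered representation with non-zero local period is detected by a test function with regular support. Test functions of this kind are the ones used in simple relative trace formulas.

The proof is not specific to classical groups. It applies to a general class of Whittaker inductions of strongly tempered pairs, see Proposition \ref{criterion} and Theorem \ref{thmAgeneral}. This class contains the Ginzburg--Rallis model and the Whittaker models, the latter being the extreme case $W=0$ of the GGP setting. For Whittaker models over $p$-adic fields, local integrability has been studied through bounds for Kloosterman sums. We refer to \cite{Ba} for $GL_3$, to \cite{Mi} for $GL_n(\mathbb{Q}_p)$, and to \cite{Ch,CCL} for work on split groups. Those papers allow non-tempered representations, which our two theorems do not. We also make no attempt to optimize $p$.

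The function $j_\pi$ is built from regularized orbital integrals of matrix coefficients, as in \cite{IZ}. In higher corank the trivial estimate for these integrals just fails to be locally integrable, so one has to find cancellation. We obtain it from two facts. First, the truncated period is a positive semi-definite hermitian form, so the Cauchy--Schwarz inequality applies. Second, an element $h$ with large $\lambda(h)$ moves a compact set into a thin neighborhood of a hypersurface, and such a neighborhood carries only a small part of the $L^2$-mass of a matrix coefficient. No exponential sum has to be evaluated.

In Section 2 we define strongly tempered models and show that the GGP models are examples. In Section 3 we prove that regularized orbital integrals are locally $L^p$, which is the main step. In Section 4 we deduce Theorems \ref{thmA} and \ref{thmB}.

\section{Strongly tempered models}
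In this section we collect the estimates that involve no oscillation. The main result is Proposition \ref{ggpmodels}.

\subsection{The Harish-Chandra function}
From now on, $\bG$ is any connected reductive group over $F$, with Lie algebra $\mfg$, and $G$ is a finite central topological extension of $\bG(F)$. For a reductive or parabolic subgroup $\bM\subset\bG$, we write $M$ for the preimage of $\bM(F)$ in $G$. Unipotent radicals lift uniquely to $G$ and are considered as subgroups.

We fix a special maximal compact subgroup $K\subset G$, a closed embedding $\bG\to SL_d$ and a $K$-invariant norm on $F^d$. Let $\|g\|\geq1$ be the maximum of the operator norms of $g$ and $g^{-1}$. Norms on finite-dimensional $F$-vector spaces are denoted by $|\cdot|$. The letter $A$ stands for a large constant that depends only on the groups and algebraic representations involved.

Let $\Xi=\Xi_G$ be the Harish-Chandra function of $G$. It satisfies $0<\Xi\leq1$ and
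\begin{equation}\label{moderate}
\Xi(xgx')\ll\|x\|^A\|x'\|^A\,\Xi(g),\qquad\text{in particular}\quad\Xi(g)\gg\|g\|^{-A}.
\end{equation}
Let $P=LU$ be a parabolic subgroup with modulus character $\delta_P$. By estimates of Harish-Chandra, see \cite[Section 1.5]{BP}, we have for all $\eps>0$ and $l\in L$
\begin{equation}\label{HC}
\int_G\Xi(g)^2\|g\|^{-\eps}dg<\infty,\qquad
\delta_P(l)^{1/2}\int_U\Xi(lu)\|lu\|^{-\eps}du\ll_\eps\Xi_L(l).
\end{equation}
We also need the unipotent estimate of R. Beuzart-Plessis \cite[Appendix B.3]{BP}. Let $N$ be the unipotent radical of a minimal parabolic subgroup and let $\bar n$ be the image of $n$ in the vector space $N/[N,N]$. Then for every $\delta>0$ there is an $\eps>0$ with
\begin{equation}\label{unipotent}
\int_N\Xi(n)\|n\|^\eps(1+|\bar n|)^{-\delta}dn<\infty.
\end{equation}
(This is proved there with a non-degenerate linear form in $\bar n$ in place of $\bar n$, which is stronger. The case $F=\mathbb{C}$ follows by restriction of scalars.)

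A unitary representation $\Pi$ of $G$ is tempered if it is weakly contained in $L^2(G)$. By \cite[Theorem 2]{CHH}, its $K$-finite vectors then satisfy
\begin{equation}\label{CHH}
|\pair{\Pi(g)v}{v'}|\leq\big(\dim\langle Kv\rangle\cdot\dim\langle Kv'\rangle\big)^{1/2}\,\Xi(g)\,\|v\|\,\|v'\|.
\end{equation}

Finally we record a standard estimate for sublevel sets.

\begin{lem}\label{sublevel}
Let $\bM$ be a connected algebraic group over $F$ and $C\subset\bM(F)$ a compact subset. Let $\mcV$ be an algebraic representation and $\xi$ a linear map from $\mcV$ to a finite-dimensional space. Assume that for every $v\neq0$, the function $g\mapsto\xi(gv)$ on $\bM(F)$ is not zero. Then there is a $b>0$ such that for all $v\neq0$ and $x>0$,
$$\Vol\{g\in C\mid|\xi(gv)|\leq x|v|\}\ll x^b.$$
\end{lem}
\begin{proof}
We may restrict $v$ to a compact subset of $\mcV\setminus\{0\}$ and then work near a point $(g_0,v_0)$. Some coordinate of $g\mapsto\xi(gv_0)$ is a non-zero regular function on $\bM$, so its germ at $g_0$ is not zero. By Weierstrass preparation there are local coordinates $g_1,\ldots,g_m$ in which this coordinate of $\xi(gv)$ is a unit times a monic polynomial in $g_1$. The coefficients of the polynomial are analytic in $(g_2,\ldots,g_m,v)$. A monic polynomial of degree $e\geq 1$ is $O(x)$ only within distance $O(x^{1/e})$ of its roots. The lemma follows by Fubini's theorem.
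\end{proof}

\subsection{Models}
We allow $\lambda$ to have several components, so that a product of two models is again a model.

\begin{defn}\label{defmodel}
A \emph{model} for $G$ consists of the following data.\smallskip\\
a) A parabolic subgroup $\bP=\bL\bU$ and a connected reductive subgroup $\mathbf{H}_0\subset\bL$ such that $\delta_P=1$ on $H_0$. Then $H:=H_0U$ is unimodular.\smallskip\\
b) An $H_0$-invariant homomorphism $\lambda=(\lambda_1,\ldots,\lambda_r):\bU\to\mathbb{G}_a^r$. We extend it to $H$ by zero on $H_0$.\smallskip\\
c) A unitary representation $\rho$ of $H$ with an $H$-stable subspace $\mcS$. The functions $m(h)=\pair{\rho(h)\phi}{\phi'}$ with $\phi,\phi'\in\mcS$ are called \emph{weights}.\smallskip\\
We require that there are an integer $k\geq1$ and cocharacters $\tau_1,\ldots,\tau_r$ of the center of $\bL$ with the following properties. Conjugation by $\tau_i(t)$ multiplies $\lambda_i$ by $t^k$ and fixes the other components of $\lambda$. For $t$ near $1$, it also fixes the homomorphism $\rho$.
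\end{defn}

\begin{defn}
The model is \emph{strongly tempered} if for every $\delta>0$ there is an $\eps>0$ such that for all weights $m$,
\begin{equation}\label{ST}
\int_H\Xi(h)\,\|h\|^\eps\,|m(h)|\,(1+|\lambda(h)|)^{-\delta}dh<\infty.
\end{equation}
\end{defn}

The next proposition reduces this condition to the pair $(L,H_0)$, in line with the terminology of \cite{WZ}. It extends \cite[Lemma 6.5.1]{BP} for unitary Bessel models and its analogue in \cite{Wan} for the Ginzburg--Rallis model, and the proof splits the integral in the same way.

\begin{prop}\label{criterion}
Consider a model and a homomorphism $\nu$ from $\bU$ to a vector group, possibly zero. The model is strongly tempered if the following conditions hold.\smallskip\\
\emph{a)} There is an $\eps_0>0$ such that for all weights $m$,
$$\int_{H_0}\Xi_L(h_0)\|h_0\|^{\eps_0}\sup_{u\in U}|m(h_0u)|\,dh_0<\infty.$$
\emph{b)} Every weight satisfies $|m(h_0u)|\ll\|h_0\|^A(1+|\nu(u)|)^{-1}$.\smallskip\\
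\emph{c)} The $L$-conjugates of $(\lambda,\nu)$ have no common zero on $U/[U,U]$ other than $0$.
\end{prop}
\begin{proof}
Let $0<\delta\leq1$.

\emph{Step 1:} We show that for some $\eps_1>0$,
\begin{equation}\label{step1}
\int_U\Xi(u)\|u\|^{\eps_1}\big(1+|(\lambda,\nu)(u)|\big)^{-\delta}du<\infty.
\end{equation}
Let $\bar u$ be the image of $u$ in $U/[U,U]$ and let $C$ be a compact neighborhood of $1$ in $L$. Conjugation by $C$ changes $\Xi(u)$, $\|u\|$ and $du$ by bounded factors. So we may replace the last factor of the integrand by its average over the $C$-conjugates of $u$. We apply Lemma \ref{sublevel} with $x=|\bar u|^{-1/2}$, which is allowed by c). It shows that this average is $\ll(1+|\bar u|)^{-\delta'}$ with $\delta'=\min(\delta,b)/2$. Now choose $N=N_LU$ with $N_L\subset L$. For $n$ in a compact subset of $N_L$ we have $|\overline{nu}|\ll1+|\bar u|$. So \eqref{step1} follows from \eqref{unipotent}.

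\emph{Step 2:} Write $h=h_0u$ and fix $0<\theta<1$ with $3A\theta\leq\eps_1/2$. First consider the region $\|h_0\|\leq\|u\|^\theta$. For fixed $u$ it has volume $\ll\|u\|^{A\theta}$. By \eqref{moderate} and b), its contribution to \eqref{ST} is
$$\ll\int_U\Xi(u)\|u\|^{3A\theta+2\eps}\big(1+|(\lambda,\nu)(u)|\big)^{-\delta}du.$$
This is finite if $\eps\leq\eps_1/4$. In the complementary region we have $\|h\|^\eps\leq\|h\|^{-\eps}\|h_0\|^{2\eps(1+1/\theta)}$. We integrate over $U$ with \eqref{HC}. By a), the result is finite if $2\eps(1+1/\theta)\leq\eps_0$.
\end{proof}

\subsection{The Gan--Gross--Prasad models}\label{ggp}
We recall the construction from \cite[Section 12]{GGP}. Let $E$ be the field of scalars of $V$. We write $V=Z\oplus V_0\oplus Z^\vee$, where $Z$ and $Z^\vee$ are dual isotropic subspaces of dimension $s$ and $V_0$ is their orthogonal complement. In the Bessel case $V_0=W\oplus Ee$ for an anisotropic vector $e$. In the Fourier--Jacobi case $V_0=W$.

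Fix a basis $z_1,\ldots,z_s$ of $Z$. The parabolic $P$ is the product of $G(W)$ and the stabilizer of the associated full flag of $Z$. Up to the covering, $L=(E^\times)^s\times G(V_0)\times G(W)$. If $s\geq1$ and $V_0\neq0$, then $U/[U,U]=E^{s-1}\oplus V_0$, with coordinates $u_1,\ldots,u_{s-1}\in E$ and $u_s\in V_0$.

In the Bessel case, $\rho$ is trivial and
$$\lambda(u)=\tr_{E/F}\big(u_1+\ldots+u_{s-1}+(u_s,e)\big).$$
We let $\tau_1(t)$ act by $t^{s+1-i}$ on $z_i$ and trivially on $V_0$, and we put $\nu=0$.

In the Fourier--Jacobi case, $\lambda(u)=\tr_{E/F}(u_1+\ldots+u_{s-1})$. The group $H$ surjects onto the Jacobi group of $W$. The representation $\rho$ is the pullback of a Weil representation and $\mcS$ is its space of smooth vectors. We let $\tau_1(t)$ act by $t^{s-i}$ on $z_i$ and trivially on $W$. Then $\tau_1$ acts trivially on the Jacobi group. We put $\nu(u)=u_s$.

If $s=0$, then $U$ is trivial and $\lambda=\nu=0$. If $V_0=0$, the model is a Whittaker model. In that case $\lambda$ is non-degenerate, $\nu=0$ and $\tau_1$ is the sum of the positive coroots.

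\begin{prop}\label{ggpmodels}
The GGP models are strongly tempered, and $\bP$ is conjugate to its opposite.
\end{prop}
\begin{proof}
There is an element $w\in G(V)$ which exchanges each line $Ez_i$ with its dual line and acts trivially on $W$. (In the orthogonal case we adjust its determinant by a sign on $e$.) It conjugates $\bP$ to its opposite.

We check the conditions of Proposition \ref{criterion}. If $V_0=0$, then $H_0$ is finite and they are clear. Otherwise, c) holds because $(E^\times)^s$ scales the coordinates $u_i$ independently and, in the Bessel case, the $G(V_0)$-orbit of $e$ spans $V_0$.

In the Bessel case, b) is trivial. For $a$ in a split torus of a reductive group, $\Xi(a)$ equals $\prod_\alpha\max(1,|\alpha(a)|_F)^{-1/2}$ up to logarithmic factors. Here $\alpha$ runs through the weights on the Lie algebra and $|\cdot|_F$ is the normalized absolute value. As a representation of $H_0$, the Lie algebra of $G(V_0)$ is the sum of the Lie algebra of $H_0$, of $W$ and of a trivial representation. By the Cartan decomposition of $H_0$, we get $\Xi_L(h_0)\ll\Xi_{H_0}(h_0)^2\|h_0\|^{-b}$ for some $b>0$. So a) follows from \eqref{HC}.

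In the Fourier--Jacobi case, $\Xi_L(h_0)\ll\Xi_{H_0}(h_0)^2$. We realize $\mcS$ as the space of Schwartz functions on a maximal isotropic subspace of $W$, with values in the Weil representation of the anisotropic kernel. Then $U$ preserves the supremum norm $\sup_x\|\phi(x)\|$. An element $a$ of a maximal split torus of $H_0$ multiplies this norm by $|\det a|_E^{1/2}$. On a suitable Weyl chamber, this factor is $\ll\|a\|^{-b}$ with $b>0$. We pair the supremum norm with the $L^1$-norm and use the Cartan decomposition to get
$$\sup_{u\in U}|m(h_0u)|\ll\|h_0\|^{-b}.$$
Again a) follows from \eqref{HC}. For b), we write $m(h_0u)=\pair{\rho(u)\phi}{\rho(h_0^{-1})\phi'}$ and use the Heisenberg commutation relations. If $F$ is non-archimedean, both $\phi$ and $\rho(h_0^{-1})\phi'$ are fixed by a lattice in $W$ of radius $\gg\|h_0\|^{-A}$. So $m(h_0u)=0$ unless $|\nu(u)|\ll\|h_0\|^A$. If $F$ is archimedean, then $|\nu(u)|\,|m(h_0u)|$ is bounded by the norms of the first derivatives of these two vectors along $W$, which are $\ll\|h_0\|^A$.
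\end{proof}

\begin{rmk}
Proposition \ref{criterion} also applies, with trivial $\rho$ and $\nu=0$, to the Whittaker model of any quasi-split group and to the Ginzburg--Rallis model of $PGL_6$. In the first case $H_0$ is trivial. In the second case $H_0=PGL_2$ and $\Xi_L\asymp\Xi_{H_0}^3$ on $H_0$.
\end{rmk}

\section{Regularized orbital integrals}
In this section we fix a strongly tempered model. We study integrals over $H$-orbits in a homogeneous space $Y$ of $G$. The main result is Theorem \ref{mainthm}. It will later be applied to the action of $G\times G$ on $Y=G$.

We fix an $\eps>0$ for which \eqref{ST} holds with $\delta=1/2$. Then for $X\geq1$,
\begin{equation}\label{trivial}
\int_{|\lambda(h)|\ll X}\Xi(h)\|h\|^\eps|m(h)|\,dh\ll X^{1/2}.
\end{equation}

\subsection{Regularization}
Fix $z\in F$ with $|z|>1$ and a positive definite function $\kappa\in C_c^\infty(F^r)$ with $\kappa(0)=1$. If $F$ is non-archimedean, we take the characteristic function of $\mathcal{O}_F^r$. For a weight $m$ and $n\geq0$, we put
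$$\chi(h):=m(h)\,\psi\big(\lambda_1(h)+\ldots+\lambda_r(h)\big),\qquad\chi_n(h):=\chi(h)\,\kappa\big(z^{-n}\lambda(h)\big).$$
For a function $\Phi$ on $H$ we define $\int_H^*\Phi\chi:=\lim_{n}\int_H\Phi\chi_n$, if the limit exists.

For $t\in(F^\times)^r$ near $1$, let $\tau(t)\in G$ be the lift of $\prod_i\tau_i(t_i^{1/k})$ which is near $1$. We write $h^t:=\tau(t)h\tau(t)^{-1}$. Then
$$m(h^t)=m(h),\qquad\lambda_i(h^t)=t_i\lambda_i(h).$$
We fix a small compact symmetric neighborhood $T$ of $1$ such that $\tau$ is defined and multiplicative on $T^4$. If $F$ is non-archimedean, then $T$ is an open subgroup of $(\mathcal{O}_F^\times)^r$. In that case we shrink $T$ so that $\tau(T)$ fixes the smooth functions under consideration, and all derivatives below are to be omitted.

The following lemma is the usual argument for the existence of Bessel periods, compare \cite[Section 7.1]{BP}.

\begin{lem}\label{average}
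Let $\Phi$ be a continuous function on $H$ such that each $t\mapsto\Phi(h^t)$ is smooth on $T$, and constant if $F$ is non-archimedean. Put $\Phi^\dagger(h):=\sup_{t\in T}\big(|\Phi(h^t)|+|\nabla_t\Phi(h^t)|\big)$ and assume that
$$M:=\int_H\Phi^\dagger(h)|m(h)|(1+|\lambda(h)|)^{-1}dh<\infty.$$
Then $\int_H\Phi\chi_n\ll M$, uniformly in $n$ and $\Phi$. The limit $\int_H^*\Phi\chi$ exists and does not depend on $\kappa$ and $z$.
\end{lem}
\begin{proof}
The integrals $\int_H\Phi\chi_n$ converge absolutely because $\kappa$ has compact support. Choose a smooth function $\beta$ with support in $T$ and $\int\beta(t)\delta_P(\tau(t))^{-1}dt=1$. We substitute $h^t$ for $h$ and average over $t$. This gives
$$\int_H\Phi\chi_n=\int_Hm(h)\Big[\int_T\beta(t)\,\Phi(h^t)\,\kappa\big(z^{-n}t\lambda(h)\big)\,\psi\Big(\sum_it_i\lambda_i(h)\Big)dt\Big]dh.$$
We claim that the bracket is $\ll\Phi^\dagger(h)(1+|\lambda(h)|)^{-1}$. If $F$ is non-archimedean, it vanishes for $\lambda(h)$ outside a compact set. If $F$ is archimedean, we integrate by parts once. Note here that the derivatives of $t\mapsto\kappa(tx)$ are bounded on $T$, uniformly in $x\in F^r$. The lemma now follows by dominated convergence.
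\end{proof}

\begin{rmk}\label{invariance}
Assume in addition that $\Phi(h)\ll\Xi(h)\|h\|^\eps$. Replacing $\lambda(h)$ by $\lambda(h)+\lambda(h')$ in the cutoff, for a fixed $h'\in H$, changes the cutoff by $O(|z|^{-n})$. By \eqref{trivial}, it changes $\int_H\Phi\chi_n$ by $O(|z|^{-n/2})$. So the substitutions $h\mapsto hh'$ and $h\mapsto h'h$ are allowed in the regularized integral.
\end{rmk}

\subsection{Positivity}
Let $Y=G\cdot y_0$ be a homogeneous space of $G$ with an invariant measure. We call $Y$ \emph{tempered} if $L^2(Y)$ is tempered. In that case \eqref{CHH} gives, for $K$-invariant $w,w'\in L^2(Y)$,
\begin{equation}\label{decay}
\int_Y|w(gy)w'(y)|\,dy\leq\Xi(g)\,\|w\|_2\|w'\|_2.
\end{equation}
For bounded measurable functions $f,f'$ on $Y$ with compact support, we define
$$B_n(f,f'):=\int_H\int_Yf(hy)\overline{f'(y)}\,\chi_n(h)\,dy\,dh.$$
This converges absolutely by \eqref{decay} and \eqref{trivial}. The next lemma is a variant of the positivity results of H. He \cite{He} and of Sakellaridis and Venkatesh \cite[Section 6.2]{SV}.

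\begin{lem}\label{positive}
Assume that $Y$ is tempered and that $m(h)=\pair{\rho(h)\phi}{\phi}$. Then $B_n$ is a positive semi-definite hermitian form.
\end{lem}
\begin{proof}
The function $\chi_n$ is a product of positive definite functions on $H$ and hence positive definite. We have to show that $B_n(f,f)\geq0$. We convolve $f$ with a non-negative $K$-finite approximate identity on $K$. The resulting functions tend to $f$ in $L^2(Y)$ and are bounded by one $K$-invariant function in $L^2(Y)$. By dominated convergence we may thus assume that $f$ is $K$-finite. Let $e$ be the idempotent of a finite set of $K$-types with $ef=f$.

By weak containment, the function $g\mapsto\int_Yf(gy)\overline{f(y)}\,dy$ is a locally uniform limit of finite sums
$$g\mapsto\sum_i\int_Gf_i(gx)\overline{f_i(x)}\,dx,\qquad f_i\in L^2(G),\quad\sum_i\|f_i\|_2^2\leq\|f\|_2^2.$$
After convolving with $e$ on both sides, we may assume $ef_i=f_i$. Then $|f_i|$ is bounded by a constant, depending only on $e$, times its own average over $K$. By \eqref{decay} for $Y=G$, all these sums are therefore $\ll\Xi(g)$, even if each $f_i$ is replaced by $|f_i|$. By dominated convergence, it suffices to treat a single $f_i$. By Fubini's theorem,
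$$\int_H\int_Gf_i(hx)\overline{f_i(x)}\chi_n(h)\,dx\,dh=\int_{H\backslash G}\int_{H\times H}f_i(hx)\overline{f_i(h'x)}\chi_n(hh'^{-1})\,dh\,dh'\,dx.$$
The inner integral on the right converges absolutely for almost all $x$. It is non-negative because $\chi_n$ is positive definite.
\end{proof}

\subsection{Translates of a compact set}
\begin{defn}\label{adapted}
The space $Y$ is \emph{adapted} to the model if there are an irreducible algebraic representation $\mcV$ of $\bG$, a $G$-equivariant map $\iota:Y\to\mcV$ and a non-zero linear form $\xi$ on $\mcV$ with the following properties.\smallskip\\
a) The stabilizer of the line through $\xi$ is $\bP$, and $|\xi(hv)|=|\xi(v)|$ for all $h\in H$.\smallskip\\
b) The image of $\iota$ is bounded away from $0$.\smallskip\\
In this case we put $\omega(y):=|\xi(\iota(y))|/|\iota(y)|$. We scale $\xi$ so that $\omega\leq1$.
\end{defn}

The function $\omega$ measures the distance to the hypersurface $\xi\circ\iota=0$. The proof of the next lemma uses the local structure theorem of Brion, Luna and Vust \cite{BLV} in the form given by F. Knop \cite{Kn}.

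\begin{lem}\label{thin}
Let $Y$ be adapted and $\Omega\subset Y$ compact. For $y\in\Omega$ and $h\in H$,
$$\omega(hy)\ll(1+|\lambda(h)|)^{-1/A}.$$
\end{lem}
\begin{proof}
If $\omega(y)=0$, then $\omega(hy)=0$. So we only consider points with $\omega(y)\neq0$. For such $y$ we define $\sigma_y\in\mfg^*$ by
$$\sigma_y(x):=\xi\big(x\cdot\iota(y)\big)/\xi\big(\iota(y)\big),\qquad x\in\mfg.$$
The map $y\mapsto\sigma_y$ is $P$-equivariant, and $|\sigma_y|\ll\omega(y)^{-1}$. The restriction of $\sigma_y$ to the Lie algebra $\mfp$ of $\bP$ is the differential of the character by which $\xi$ transforms. So $\sigma_y\in\sigma_0+\mfp^\perp$, where $\sigma_0$ is the $L$-invariant extension of this differential to $\mfg$.

Since the stabilizer of the line through $\xi$ is exactly $\bP$, the form $\sigma_0$ does not vanish on any coroot belonging to $\bU$. Hence $u\mapsto u\sigma_0$ is an isomorphism of varieties $\bU\to\sigma_0+\mfp^\perp$. Write $\sigma_y=u_y\sigma_0$ and put $\Lambda(y):=\lambda(u_y)$. This is a polynomial in $\sigma_y$, so $|\Lambda(y)|\ll\omega(y)^{-A}$. For $h=uh_0$ we have $u_{hy}=u\cdot h_0u_yh_0^{-1}$, and therefore
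$$\Lambda(hy)=\lambda(h)+\Lambda(y).$$
Now let $y\in\Omega$. By Definition \ref{adapted}, we have $\omega(hy)\ll|\xi(\iota(y))|\ll\omega(y)$. It follows that $|\lambda(h)|\ll\omega(hy)^{-A}+\omega(y)^{-A}\ll\omega(hy)^{-A}$.
\end{proof}

\subsection{Local integrability}
For $y\in Y$, let $\|y\|:=\inf\{\|g\|\mid gy_0=y\}$. For $\eta>0$, let $\mcC_\eta(Y)$ be the space of smooth functions $c$ on $Y$ such that $\|y\|^{-\eta}Dc(y)$ lies in $L^2(Y)$ for all $D$ in the enveloping algebra of the real Lie algebra of $G$. We write $\mcN(c)$ for the sum of these $L^2$-norms, where $D$ runs through a basis of the elements of degree $\leq\dim_{\mathbb{R}}G+1$. If $F$ is non-archimedean, we only take $D=1$, and smooth means invariant under an open subgroup of $G$. Implied constants may then depend on this subgroup.

\begin{thm}\label{mainthm}
Let $Y$ be tempered and adapted. There are $p>1$ and $\eta>0$ with the following property. For every weight $m$ and every $c\in\mcC_\eta(Y)$, the integrals
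$$I_n(y):=\int_Hc(hy)\chi_n(h)\,dh$$
converge absolutely for almost all $y$, and the $I_n$ converge in $L^p_\loc(Y)$ to a function $j_c$. For compact $\Omega\subset Y$ we have $\|j_c\|_{L^p(\Omega)}\ll_{\Omega,m}\mcN(c)$. In particular, for $f\in C_c^\infty(Y)$,
\begin{equation}\label{represent}
\int_H^*\Big(\int_Yc(hy)f(y)\,dy\Big)\chi(h)\,dh=\int_Yj_c(y)f(y)\,dy.
\end{equation}
\end{thm}
\begin{proof}
By polarization we may assume $m(h)=\pair{\rho(h)\phi}{\phi}$. We also assume that $\mcN(c)\leq1$ and that $\Omega$ is $K$-invariant. By \eqref{moderate}, we can fix $0<\theta<1$ with $\Xi(h)^{-\theta}\ll\|h\|^{\eps/2}$. We put $R:=4/\eps$ and assume $\eta\leq\eps/2$. One more condition on $\eta$ will appear in Step 4. Throughout, $X:=|z|^n$ with $n\geq 1$. Note that $\chi_n$ and $\chi_{n-1}$ are supported in $|\lambda|\ll X$.

\emph{Step 1: A majorant.}
Let $C=CK$ be a fixed compact neighborhood of $1$ in $G$ which contains $\tau(T)$. We define
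$$w(y):=\|y\|^{-\eta}\sup_{g\in C}\big(|c(gy)|+|\nabla c(gy)|\big),$$
where $\nabla c$ is the vector of derivatives along a basis of the Lie algebra. We define $w'$ in the same way with $C\cdot C$ in place of $C$. Both functions are $K$-invariant, and $w(gy)\ll w'(y)$ for $g\in C$. We apply the Sobolev inequality to $g\mapsto c(gy)$ and integrate over $y$. This gives $\|w\|_2,\|w'\|_2\ll1$. In the non-archimedean case the same bound holds because the supremum runs over finitely many translates of $c$.

We claim that for all $x>0$,
\begin{equation}\label{mass}
\int_{\omega(y)\leq x}w(y)^2dy\ll x^b,
\end{equation}
where $b>0$ depends only on $\mcV$, $\xi$ and $C$. Indeed, we substitute $gy$ for $y$ and average over $g\in C$. The integral is then
$$\ll\int_Yw'(y)^2\,\Vol\{g\in C\mid\omega(gy)\leq x\}\,dy.$$
As $\mcV$ is irreducible, Lemma \ref{sublevel} bounds the volume by $O(x^b)$, uniformly in $y$.

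\emph{Step 2: The trivial bound.}
For $y\in\Omega$ we have $|c(hy)|\ll\|h\|^\eta w(hy)$. By \eqref{decay},
\begin{equation}\label{L1L2}
\|c(h\,\cdot)\|_{L^1(\Omega)}\ll\|h\|^\eta\,\Xi(h),\qquad\|c(h\,\cdot)\|_{L^2(\Omega)}\ll\|h\|^\eta.
\end{equation}
Put $p_0:=2/(2-\theta)>1$. By H\"older's inequality, the norm in $L^{p_0}(\Omega)$ is $\ll\|h\|^\eta\,\Xi(h)^{1-\theta}\ll\|h\|^\eps\,\Xi(h)$. By Minkowski's inequality and \eqref{trivial}, the integral $I_n$ converges absolutely almost everywhere and
\begin{equation}\label{p0bound}
\|I_n\|_{L^{p_0}(\Omega)}\ll X^{1/2}.
\end{equation}
This also holds for $n=0$. In the next three steps we show that for some $\delta_0>0$,
\begin{equation}\label{saving}
\|I_n-I_{n-1}\|_{L^1(\Omega)}\ll X^{-\delta_0}.
\end{equation}

\emph{Step 3: Cutting off $c$.}
Consider the compact sets
$$H(X):=\{h\in H\mid|\lambda(h)|\geq X^{1/2},\ \|h\|\leq X^R\},\qquad Q:=H(X)\,\Omega,\qquad Q':=\tau(T^3)\,Q.$$
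On $Q'$ we have $\|y\|\ll X^R$. By Lemma \ref{thin}, we also have $\omega\ll X^{-1/(2A)}$ on $Q'$, since $\tau(T^3)\subset P$ changes $\omega$ by bounded factors. So \eqref{mass} gives
\begin{equation}\label{smallmass}
\|w1_{Q'}\|_2^2\ll X^{-\gamma},\qquad\gamma:=b/(2A).
\end{equation}
Let $\beta_0\geq0$ be a smooth function with support in $T$ and $\int\beta_0(t)\,d^\times t=1$. In the non-archimedean case we take it constant on $T$. We define
$$\alpha(y):=\int_T\beta_0(t)\,1_{\tau(T)Q}\big(\tau(t)y\big)\,d^\times t,\qquad c_X:=\alpha\cdot c.$$
Then $0\leq\alpha\leq1$ and $\alpha=1$ on $Q$. The function $t\mapsto\alpha(\tau(t)y)$ on $T$ vanishes unless $y\in Q'$. It is smooth, with derivatives bounded independently of $X$ and $y$, and it is constant in the non-archimedean case. Hence for $t\in T$,
\begin{equation}\label{cutoff}
|c_X(\tau(t)y)|+|\nabla_t\,c_X(\tau(t)y)|\ll X^{R\eta}\,(w1_{Q'})(y).
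\end{equation}

Let $f$ be a measurable function with $|f|\leq1_\Omega$. We claim that
\begin{equation}\label{reduction}
\int_Y(I_n-I_{n-1})\overline f\,dy=B_n(c_X,f)-B_{n-1}(c_X,f)+O(X^{-1/4}).
\end{equation}
Indeed, $c(hy)=c_X(hy)$ for $h\in H(X)$ and $y\in\Omega$. By \eqref{L1L2}, the error is therefore
$$\ll\int_{H\setminus H(X)}\Xi(h)\|h\|^\eta\,|\chi_n(h)-\chi_{n-1}(h)|\,dh.$$
If $|\lambda(h)|<X^{1/2}$, then $|\chi_n-\chi_{n-1}|\ll X^{-1/2}|m|$ because $\kappa$ is Lipschitz. By \eqref{trivial}, these $h$ contribute $O(X^{-1/2+1/4})$. If $\|h\|>X^R$, then $\|h\|^\eta\leq X^{-2}\|h\|^\eps$. By \eqref{trivial}, these $h$ contribute $O(X^{-2+1/2})$. This proves \eqref{reduction}.

\emph{Step 4: The diagonal terms.}
We apply Lemma \ref{average} to $\Phi(h):=\int_Yc_X(hy)\overline{c_X(y)}\,dy$. The invariance of the measure gives
$$\Phi(h^t)=\int_Yc_X\big(\tau(t)hy\big)\,\overline{c_X\big(\tau(t)y\big)}\,dy.$$
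By \eqref{cutoff}, we get
$$\Phi^\dagger(h)\ll X^{2R\eta}\int_Y(w1_{Q'})(hy)\,(w1_{Q'})(y)\,dy.$$
The last integral is $\ll\Xi(h)$ by \eqref{decay}, and it is $\ll X^{-\gamma}$ by \eqref{smallmass}. So it is $\ll\Xi(h)^{1-\theta}X^{-\gamma\theta}$. We now require $\eta\leq\gamma\theta/(4R)$. Then $\Phi^\dagger(h)\ll X^{-\gamma\theta/2}\,\Xi(h)\|h\|^\eps$. By Lemma \ref{average} and \eqref{ST}, we get for $n'\in\{n-1,n\}$
\begin{equation}\label{diag1}
B_{n'}(c_X,c_X)\ll X^{-\gamma\theta/2}.
\end{equation}
For $f$ we use no oscillation. By \eqref{decay} and by \eqref{ST} with $\delta=\gamma\theta/4$,
\begin{equation}\label{diag2}
B_{n'}(f,f)\ll\int_{|\lambda(h)|\ll X}\Xi(h)|m(h)|\,dh\ll X^{\gamma\theta/4}.
\end{equation}

\emph{Step 5: Conclusion.}
By Lemma \ref{positive}, the Cauchy--Schwarz inequality holds for $B_{n'}$. So \eqref{diag1} and \eqref{diag2} give $B_{n'}(c_X,f)\ll X^{-\gamma\theta/8}$. We insert this into \eqref{reduction} and take the supremum over $f$. This proves \eqref{saving} with $\delta_0=\min(1/4,\gamma\theta/8)$.

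Finally we interpolate between \eqref{saving} and \eqref{p0bound}. Define $p>1$ by $1/p=(1-\delta_0)+\delta_0/p_0$. Then
$$\|I_n-I_{n-1}\|_{L^p(\Omega)}\ll X^{-\delta_0(1-\delta_0)+\delta_0/2}\leq|z|^{-n\delta_0/4}.$$
So the $I_n$ converge in $L^p(\Omega)$, and the limit has norm $O(1)$. The numbers $p$ and $\eta$ do not depend on $c$, $m$ or $\Omega$. Identity \eqref{represent} follows by Fubini's theorem for each $n$.
\end{proof}

\begin{rmk}
Condition b) of Definition \ref{adapted} cannot be dropped. Take the Whittaker model of $SL_2$ over a non-archimedean field with residue field $\mathbb{F}_q$ and unramified $\psi$. The space $Y=F^2\setminus\{0\}$ is tempered, and $c(y)=\max(|y_1|_F,|y_2|_F)^{-1}$ lies in every $\mcC_\eta(Y)$. For $y_2\neq0$ one finds
$$\lim_nI_n(y)=(1-q^{-1})\,|y_2|_F^{-1}\,\psi(-y_1/y_2).$$
This function is not integrable near $(1,0)$.
\end{rmk}

\section{The Regularity Theorem}
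In this section we fix a strongly tempered model for $G$ such that $\bP$ is conjugate to its opposite.

\subsection{The doubled model}
The data $\big(P\times P,\ H_0\times H_0,\ (\lambda,-\lambda),\ \rho\boxtimes\overline\rho\big)$, together with the algebraic tensor product $\mcS\otimes\overline\mcS$, form a model for $G\times G$. It is strongly tempered, as one sees by applying \eqref{ST} with $\delta/2$ to both factors. We use the cutoff $\kappa\otimes\kappa$ for it. The group $G\times G$ acts on $Y=G$ by $(x,x')\cdot g=xgx'^{-1}$.

\begin{lem}\label{doubled}
The space $Y=G$ is tempered and adapted to the doubled model.
\end{lem}
\begin{proof}
By the Plancherel theorem, $L^2(G)$ is a direct integral of representations $\pi\boxtimes\overline\pi$ with tempered $\pi$. So $Y$ is tempered.

Let $\mfu$ be the Lie algebra of $\bU$, of dimension $d$, and let $e$ span the line $\bigwedge^d\mfu\subset\bigwedge^d\mfg$. The stabilizer of this line is $\bP$, which acts on it by the determinant on $\mfu$. This character has absolute value $1$ on $H$. The vector $e$ generates an absolutely irreducible representation $\mcV_1$, whose highest weight is the sum of the roots in $\bU$. It is self-dual because $\bP$ is conjugate to its opposite. We take the irreducible representation $\mcV:=\End(\mcV_1)$ of $\bG\times\bG$ and the linear form $\xi:=e\otimes e\in\mcV_1\otimes\mcV_1\cong\mcV^*$. Let $\iota(g)$ be the action of $g$ on $\mcV_1$. It has determinant $1$, since $\mcV_1$ is self-dual and $\bG$ is connected. So $\iota$ is bounded away from $0$.
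\end{proof}

From now on, $p$ denotes the exponent of Theorem \ref{mainthm} for the doubled model and $Y=G$.

\subsection{Relative characters}
Let $\pi$ be an irreducible tempered representation of $G$. Let $\mcE(\pi)$ be the space of operators $S$ on $\pi$ all of whose two-sided derivatives are of trace class. If $F$ is non-archimedean, it is the space of operators that are bi-invariant under an open subgroup. It contains $\pi(f)$ for $f\in C_c^\infty(G)$. The operators $S_{v,v'}:=\pair{\,\cdot\,}{v'}v$, for smooth vectors $v,v'$, span a dense subspace.

For $S\in\mcE(\pi)$, put $c_S(g):=\tr(\pi(g)S)$. We decompose $S$ into $K$-types on both sides and apply \eqref{CHH}. This gives the standard estimates (compare \cite[Section 2.2]{BP})
\begin{equation}\label{coefficient}
|c_S(g)|\ll\Xi(g)\,q(S),\qquad|\pair{\pi(x)S\pi(x'^{-1})v}{v'}|\ll_{v,v'}\Xi(x)\Xi(x')\,q(S).
\end{equation}
Here $q(S)$ is the sum of the trace norms of finitely many derivatives of $S$, and the first estimate is uniform in $\pi$. In the non-archimedean case the constants depend on the open subgroup. The same estimates hold for all derivatives. By \eqref{HC}, it follows that $c_S\in\mcC_\eta(G)$ for every $\eta>0$. By Lemma \ref{average},
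$$J_\pi(S):=\int_H^*c_S(h)\chi(h)\,dh$$
is a continuous linear form on $\mcE(\pi)$. The relative character is $J_\pi(f):=J_\pi(\pi(f))$.

We write $\chi_{\phi,\phi'}$ for the function $\chi$ attached to $\phi,\phi'\in\mcS$. The local period is the hermitian form on $\pi^\infty\otimes\mcS$ given by
$$\mcL_\pi(v\otimes\phi,\,v'\otimes\phi'):=\int_H^*\pair{\pi(h)v}{v'}\,\chi_{\phi,\phi'}(h)\,dh.$$

\begin{thm}\label{thmAgeneral}
Let $\pi$ be an irreducible tempered representation such that $\mcL_\pi$ has finite rank. Then for all $\phi,\phi'\in\mcS$, the relative character $J_\pi$ is given by a function $j_\pi\in L^p_\loc(G)$.
\end{thm}
\begin{proof}
Choose pure tensors $x_i=v_i\otimes\phi_i$ which form a basis modulo the radical of $\mcL_\pi$. There are constants $a_{ik}$ such that
$$\mcL_\pi(x,x')=\sum_{i,k}a_{ik}\,\mcL_\pi(x,x_i)\,\overline{\mcL_\pi(x',x_k)}.$$
We claim that for all $S\in\mcE(\pi)$,
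\begin{equation}\label{twosided}
J_\pi(S)=\sum_{i,k}a_{ik}\int^*_{H\times H}\pair{\pi(h_1)S\pi(h_2^{-1})v_k}{v_i}\,\chi_{\phi,\phi_i}(h_1)\,\overline{\chi_{\phi',\phi_k}(h_2)}\,dh_1dh_2.
\end{equation}
For $S=S_{v,v'}$, the matrix coefficient in the integral equals $\pair{\pi(h_1)v}{v_i}\overline{\pair{\pi(h_2)v'}{v_k}}$. So in this case \eqref{twosided} is the previous identity for $x=v\otimes\phi$ and $x'=v'\otimes\phi'$. Both sides are continuous in $S$ by \eqref{coefficient} and Lemma \ref{average}. This proves the claim.

Now let $S=\pi(f)$ and $c_{ik}(g):=\pair{\pi(g)v_k}{v_i}$. Then
$$\pair{\pi(h_1)\pi(f)\pi(h_2^{-1})v_k}{v_i}=\int_Gc_{ik}(h_1gh_2^{-1})f(g)\,dg.$$
So each integral in \eqref{twosided} is the left hand side of \eqref{represent} for the doubled model. By Lemma \ref{doubled} and Theorem \ref{mainthm}, it is given by a function in $L^p_\loc(G)$.
\end{proof}

\emph{Proof of Theorem \ref{thmA}.}
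By Proposition \ref{ggpmodels}, the GGP models satisfy the assumptions of this section. By Remark \ref{invariance}, each $\mcL_\pi(\,\cdot\,,x')$ is an $H$-invariant linear form on $\pi^\infty\otimes\mcS\otimes(\psi\circ\lambda)$. If $F$ is archimedean, it is continuous by the Banach--Steinhaus theorem, being an iterated pointwise limit of integrals over compact sets. The space of such forms has dimension at most one. For non-archimedean $F$ this is \cite[Sections 14--16]{GGP}, together with the theorems quoted there. For archimedean $F$ it is proved in \cite{JSZ} and \cite{LS}. So $\mcL_\pi$ has rank at most one, and Theorem \ref{thmAgeneral} applies. $\hfill\qed$

\subsection{Fourier inversion}
We now consider the Bessel case, with $\chi=\psi\circ\lambda$. Let us first define $G_\reg$. The function $\Delta:=\xi\circ\iota$ from Lemma \ref{doubled} is $H\times H$-invariant. Its non-vanishing locus is the big cell $ULwU$, where $w$ is as in the proof of Proposition \ref{ggpmodels}. The big cell is a $U\times U$-torsor over $Lw$. As $w$ centralizes $H_0$, the action of $H_0\times H_0$ on $Lw$ is that of the corank one pair $W\subset V_0$, times a trivial action on $(E^\times)^s$. Its generic orbits are closed and have trivial stabilizer, see \cite{RS}. So there is a non-zero invariant regular function on $Lw$ on whose non-vanishing locus the action is proper. We pull it back to the big cell and multiply it by a high power of $\Delta$. The result is an $H\times H$-invariant regular function on $\bG$, and $G_\reg$ is its non-vanishing locus.

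\emph{Proof of Theorem \ref{thmB}.}
By Remark \ref{invariance}, we have $j_\pi(h_1gh_2)=\chi(h_1h_2)^{-1}j_\pi(g)$ almost everywhere. The function $fj_\pi$ is integrable by Theorem \ref{thmA}. We integrate it over $G_\reg$, first along the orbits of $H\times H$ and then with respect to the quotient measure. This gives \eqref{weyl}.

For \eqref{inversion}, we first show that for all $S\in\mcE(\pi)$,
\begin{equation}\label{rankone}
j_{c_S}=J_\pi(S)\cdot j_\pi.
\end{equation}
By continuity we may assume $S=S_{v,v'}$. By \eqref{represent}, we then have to prove that
$$\int^*_{H\times H}\pair{\pi(h_1)S'\pi(h_2^{-1})v}{v'}\,\chi(h_1)\overline{\chi(h_2)}\,dh_1dh_2=J_\pi(S)J_\pi(S')$$
for $S'=\pi(f')$ with $f'\in C_c^\infty(G)$. Again by continuity, we may take $S'=S_{u,u'}$ instead. The identity then reads $\mcL_\pi(u,v')\mcL_\pi(v,u')=\mcL_\pi(v,v')\mcL_\pi(u,u')$. It holds because $\mcL_\pi$ has rank at most one.

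Put $f^*(g):=\overline{f(g^{-1})}$ and $c_\pi:=c_{\pi(f^*)}$. By \cite{DM}, every test function is a finite sum of convolutions of test functions. So its trace norm in $\pi$ is $\mu$-integrable, by the Plancherel theorem and the Cauchy--Schwarz inequality. Together with \eqref{coefficient}, this shows that
$$\overline f=\int c_\pi\,d\mu(\pi),\qquad\int\mcN(c_\pi)\,d\mu(\pi)<\infty.$$
In the non-archimedean case, all $c_\pi$ are bi-invariant under the same open subgroup. The linear map $c\mapsto j_c$ is bounded for $\mcN$ by Theorem \ref{mainthm}. Therefore $j_{\overline f}=\int j_{c_\pi}\,d\mu(\pi)$, with absolute convergence in $L^p_\loc(G)$. By \eqref{rankone} we have $j_{c_\pi}=J_\pi(f^*)j_\pi=\overline{J_\pi(f)}\,j_\pi$.

It remains to identify $j_{\overline f}$. For $c=\overline f$ and $g\in G_\reg$, the integral $I_n(g)$ runs over a fixed compact subset of $H\times H$. So it tends to $\overline{\Orb_g(f)}$. Hence $j_{\overline f}(g)=\overline{\Orb_g(f)}$ almost everywhere, and \eqref{inversion} follows by complex conjugation. $\hfill\qed$

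\begin{thebibliography}{99}

\bibitem{AGM} A. Aizenbud, D. Gourevitch, A. Minchenko, \emph{Holonomicity of relative characters and applications to multiplicity bounds for spherical pairs}, Selecta Math. \textbf{22} (2016), 2325--2345.

\bibitem{Ba} E. M. Baruch, \emph{Bessel distributions for $GL(3)$ over the $p$-adics}, Pacific J. Math. \textbf{217} (2004), 11--27.

\bibitem{BP} R. Beuzart-Plessis, \emph{A local trace formula for the Gan--Gross--Prasad conjecture for unitary groups: the archimedean case}, Ast\'erisque \textbf{418} (2020), arXiv:1506.01452.

\bibitem{BLV} M. Brion, D. Luna, Th. Vust, \emph{Espaces homog\`enes sph\'eriques}, Invent. Math. \textbf{84} (1986), 617--632.

\bibitem{CCL} L. Cai, J. Chai, Y. Liu, \emph{Bessel distributions and Kloosterman sums}, arXiv:2606.29852.

\bibitem{Ch} J. Chai, \emph{Local integrability of Bessel functions on split groups}, arXiv:1610.03616.

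\bibitem{CHH} M. Cowling, U. Haagerup, R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. \textbf{387} (1988), 97--110.

\bibitem{DM} J. Dixmier, P. Malliavin, \emph{Factorisations de fonctions et de vecteurs ind\'efiniment diff\'erentiables}, Bull. Sci. Math. \textbf{102} (1978), 307--330.

\bibitem{GGP} W. T. Gan, B. H. Gross, D. Prasad, \emph{Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque \textbf{346} (2012), 1--109.

\bibitem{He} H. He, \emph{Unitary representations and theta correspondence for type I classical groups}, J. Funct. Anal. \textbf{199} (2003), 92--121.

\bibitem{IZ} A. Ichino, W. Zhang, \emph{Spherical characters for a strongly tempered pair}, appendix to: W. Zhang, \emph{Fourier transform and the global Gan--Gross--Prasad conjecture for unitary groups}, Ann. of Math. \textbf{180} (2014), 971--1049.

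\bibitem{JSZ} D. Jiang, B. Sun, C.-B. Zhu, \emph{Uniqueness of Bessel models: the archimedean case}, Geom. Funct. Anal. \textbf{20} (2010), 690--709.

\bibitem{Kn} F. Knop, \emph{The asymptotic behavior of invariant collective motion}, Invent. Math. \textbf{116} (1994), 309--328.

\bibitem{LS} Y. Liu, B. Sun, \emph{Uniqueness of Fourier--Jacobi models: the Archimedean case}, J. Funct. Anal. \textbf{265} (2013), 3325--3344.

\bibitem{Mi} X. Miao, \emph{Bessel functions and Kloosterman integrals on $GL(n)$}, arXiv:2208.01016.

\bibitem{RS} S. Rallis, G. Schiffmann, \emph{Multiplicity one conjectures}, arXiv:0705.2168.

\bibitem{SV} Y. Sakellaridis, A. Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque \textbf{396} (2017).

\bibitem{Wan} C. Wan, \emph{Multiplicity one theorem for the Ginzburg--Rallis model: the tempered case}, arXiv:1608.03840.

\bibitem{WZ} C. Wan, L. Zhang, \emph{Periods of automorphic forms associated to strongly tempered spherical varieties}, arXiv:2102.03695.

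\end{thebibliography}

\end{document}
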